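# Spin(7)–instantons, positive 4–forms, and Cayley submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closed cone spanned by the second Chern classes of Spin(7)–instantons on any compact manifold with holonomy Spin(7). Every rational class containing a strictly positive 4–form has a multiple which is the second Chern class of an irreducible instanton, and the form itself is a uniform limit of normalised Chern–Weil forms. As an application, every compact Cayley submanifold is a limit of normalised energy densities of irreducible instantons.

## 1 Introduction

Throughout this article $(X,\Phi)$ is a compact connected 8–manifold with holonomy equal to Spin(7). The 4–form $\Phi$ splits $\Lambda^2$ into $\Lambda^2_7\oplus\Lambda^2_{21}$, and a connection is a **Spin(7)–instanton** if $\pi_7F_A=0$. Donaldson and Thomas [DT98] proposed to develop gauge theory around this equation. The first question in such a theory is which characteristic classes occur. In dimension four the answer for large charge is due to Taubes [Tau84].

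In dimension eight much less is known. Apart from abelian instantons and those induced by the Levi-Civita connection, the compact examples with full holonomy come from gluing. Lewis [Lew98], Tanaka [Tan12], and Galdeano, Platt, Tanaka and Wang [GPTW23] work on Joyce's manifolds near their orbifold limits. Tian [Tia00] showed that instantons can concentrate along Cayley cycles. Walpuski [Wal17] proved a partial converse, which requires an unobstructed instanton, an unobstructed Cayley submanifold and an unobstructed Fueter section; see also [Bre03].

There is an evident necessary condition. Following Donaldson and Segal [DS11, §3.1], let $\mathcal P\subset\Lambda^4$ be the convex cone generated by the forms $-\omega\wedge\omega$ with $\omega\in\Lambda^2_{21}$. It spans $(\Lambda^4_7)^\perp$. A 4–form is **positive** if it takes values in $\mathcal P$, and **strictly positive** if it takes values in the interior of $\mathcal P$ in $(\Lambda^4_7)^\perp$. The Chern–Weil form $c_2(A)=\frac1{8\pi^2}\operatorname{tr}(F_A\wedge F_A)$ of an instanton on an SU($r$)–bundle is closed and positive. Our main result says that, asymptotically, there is no further constraint.

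**Theorem 1.1.** *Let $\psi$ be a smooth, closed, strictly positive 4–form on $X$ with $[\psi]\in H^4(X;\mathbf Q)$, and let $\varepsilon>0$. Then there are an irreducible Spin(7)–instanton $A$ on an $\mathrm{SU}(r)$–bundle $E$, for some $r$, and a rational number $m>1/\varepsilon$ such that*
$$c_2(E)=m[\psi]\in H^4(X;\mathbf Q)\qquad\text{and}\qquad\|m^{-1}c_2(A)-\psi\|_{L^\infty}<\varepsilon .$$

**Corollary 1.2.** *Let $\mathcal C\subset H^4(X;\mathbf R)$ be the closed convex cone generated by the second Chern classes of $\mathrm{SU}(r)$–bundles, of any rank, which carry a Spin(7)–instanton. A class lies in the interior of $\mathcal C$ if and only if it contains a strictly positive form. The interior contains $[\Phi]$, and every rational ray in it is realised by irreducible instantons.*

These statements are analogous to Kodaira's embedding theorem and its refinement by Tian [Tia90]. They also give a gauge-theoretic counterpart to the Hodge-type questions of Harvey and Lawson [HL09].

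The proof does not glue along a submanifold. We first build a connection of high rank which locally resembles a sum of abelian instantons with very large curvature. Its linearised operator can have a huge cokernel, so we remove the error with the *quadratic* term of the equation, evaluated on lowest Landau levels. Such condensates are familiar in physics [AO80, GGP00]. Here they have to be arranged with estimates that do not depend on the rank.

Theorem 1.1 yields a converse to Tian's theorem, up to normalisation, which needs no Fueter section and no unobstructedness.

**Theorem 1.3.** *For every compact Cayley submanifold $Q\subset X$ there are irreducible Spin(7)–instantons $A_i$ and numbers $m_i\to\infty$ such that $m_i^{-1}c_2(A_i)$ converges to $Q$ as a current. In particular, $(8\pi^2m_i)^{-1}|F_{A_i}|^2\mathrm{vol}$ converges to the volume measure of $Q$.*

**Remark 1.4.** The rank and the multiplicity tend to infinity in these theorems. Unlike [Wal17], they say nothing about a fixed bundle, and we do not prove that the instantons are unobstructed. Theorem 1.3 extends to any closed current which is a limit of smooth closed positive forms. We do not know whether every singular Cayley cycle is such a limit.

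## 2 Review of Spin(7)–geometry

We use the following facts from [Joy00, Chapter 10]. Identify $\Lambda^2$ with $\mathfrak{so}(8)$. The bracket action of $\Lambda^2_{21}$ on $\Lambda^2_7$ identifies $\Lambda^2_{21}$ with $\mathfrak{so}(7)$. Non-zero elements of $\Lambda^2_7$ are multiples of complex structures. We have
$$\Lambda^4=\Lambda^4_1\oplus\Lambda^4_7\oplus\Lambda^4_{27}\oplus\Lambda^4_{35},\qquad\Lambda^4_7=\{u\cdot\Phi:u\in\Lambda^2_7\},$$
and the first three summands make up the self-dual forms. Symmetric endomorphisms map $\Phi$ into $\Lambda^4_1\oplus\Lambda^4_{35}$.

The Hodge Laplacian $\Delta$ respects these splittings. The operator $\pi_7dd^*$ equals $\frac14\Delta$ on $\Omega^2_7$ and $\frac12\Delta$ on $\Omega^4_7$. Because the holonomy is Spin(7), both operators are invertible and $X$ is simply connected.

**Proposition 2.1.** *For $\omega\in\Lambda^2$ and $u\in\Lambda^2_7$,*
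$$\langle\omega\wedge\omega,u\cdot\Phi\rangle=8\langle\pi_7\omega,[\pi_{21}\omega,u]\rangle.\tag{2.1}$$
*The cone $\mathcal P$ spans $(\Lambda^4_7)^\perp$ and contains the volume forms of Cayley planes. The form $\Phi$ is strictly positive.*

*Proof.* The left-hand side of (2.1) is $-2\langle[u,\omega]\wedge\omega,\Phi\rangle=-2\langle[u,\omega],4\pi_7\omega-\omega\rangle$, which gives the formula. Thus $\mathcal P\perp\Lambda^4_7$.

The anti-self-dual forms on a Cayley plane lie in $\Lambda^2_{21}$, so its volume form lies in $\mathcal P$. This form is not self-dual. Its self-dual part has squared norm $\frac12$, and its $\Lambda^4_1$–component has squared norm $\frac1{14}$. So it has non-zero components in all three summands of $(\Lambda^4_7)^\perp$. Finally, averaging an interior point over Spin(7) gives a positive multiple of $\Phi$. ∎

We work with the Hermitian curvature $F=iF_A$ and write $\psi(A)=-\operatorname{tr}F\wedge F$. If $B$ is a 1–form with values in Hermitian endomorphisms, then $A-iB$ is an instanton if and only if
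$$\pi_7F+DB+q(B)=0,\qquad D:=\pi_7d_A,\quad q(B):=-i\pi_7(B\wedge B).$$
By the Weitzenböck formula, $4DD^*-\nabla^*\nabla$ is of order zero and linear in $[F,\cdot\,]$.

A set of vectors **positively spans** a vector space if the convex cone it generates is the whole space.

## 3 Abelian instantons over $\mathbf R^8$

### 3.1 Landau levels

For $\beta\in\Lambda^2_{21}$ let $L_\beta$ be the line bundle over $\mathbf R^8$ with $F=\beta$, in radial gauge. Up to Spin(7), $\beta=\sum\lambda_j\,dx_j\wedge dy_j$ on $\mathbf C^4$ with $\sum\lambda_j=0$. Call $\beta$ **ample** if $\beta^4<0$. In this case we can arrange that $\lambda_1<0<\lambda_2,\lambda_3,\lambda_4$. A pair $(\omega,\omega')$ is ample if $\omega-\omega'$ is.

On $L_\beta$, the operator $4DD^*-\nabla^*\nabla$ is a constant matrix with eigenvalues $0$ and $\pm2(\lambda_1+\lambda_j)$, $j=2,3,4$, while $\nabla^*\nabla\ge\sum|\lambda_j|$. Hence $4DD^*\ge2\min|\lambda_j|$ if $\beta$ is ample. By Mehler's formula the kernel $K_T(x,y;\beta)$ of $e^{-TDD^*}$ is a Gaussian, is smooth in $\beta$, and satisfies
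$$K_T(x,y;\beta)=T^{-4}K_1(x/\sqrt T,y/\sqrt T;T\beta).\tag{3.1}$$
For $\beta$ in a compact set of ample forms and $T\ge1$, the same formula gives
$$\int|\partial_\beta^jK_T(0,y;\beta)|\,dy\le c_je^{-T/c}.\tag{3.2}$$

Let $\beta$ be ample. A **mode** of $L_\beta$ is a 1–form
$$p(\bar z_1,z_2,z_3,z_4)\,e^{-\sum|\lambda_j||z_j|^2/4}\,d\bar z_1$$
with $p$ a polynomial. Modes are annihilated by $\bar\partial$ and $\bar\partial^*$, hence by $D$ and $d^*$. Let $\vartheta_\beta$ be a mode with $p$ constant, normalised so that
$$J(\beta):=-i\int\pi_7(\vartheta_\beta\wedge\bar\vartheta_\beta)$$
is a unit vector. This vector is a multiple of the Kähler form, so $[\beta,J(\beta)]=0$. The map $J$ is odd and equivariant, hence a submersion onto $S^6$. The fibre $J^{-1}(v)$ is an open subset of the stabiliser $\mathfrak{so}(6)_v$.

Let $\theta(\beta)$ be a unit multiple of $d\bar z_1$. Let $I(\beta)$ be the complex structure for which $\bar z_1,z_2,z_3,z_4$ are holomorphic. Call ample forms $\beta,\beta'$ **transverse** if $I(\beta)+I(\beta')$ is invertible. In that case the products $p\,\overline{p'}$ of the polynomials occurring in their modes span all polynomials on $\mathbf R^8$.

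If $\beta\in\mathfrak{so}(7)$ has eigenvalues $0,\pm ia,\pm ib,\pm ic$ with $a,b,c>0$, then its eigenvalues on $\mathbf C^8$ are $\frac i2(\pm a\pm b\pm c)$. The extreme ones are simple, and $\theta(\beta)$ spans an extreme eigenline. Moreover, $J$ is proportional to $-i\pi_7(\theta\wedge\bar\theta)$, and $I$ arises from the complex structure of $J$ by changing the sign on the real plane of $\theta$. Thus the line $\mathbf C\theta$ and $I$ extend real-analytically to all $\beta$ of rank six. The complement of this set has codimension three.

Fix a small tubular neighbourhood $\Omega$ of the orbit of an ample form, such that $\bar\Omega$ consists of ample forms. It is connected and $\Omega=-\Omega$. Set
$$S:=[0,1]\cdot\bar\Omega .$$
There is $K>1$ such that $(\omega,\omega')$ is ample whenever $\omega\in S\setminus\{0\}$ and $|\omega|\ge K|\omega'|$.

### 3.2 The core

The **moment** of a finite family $(y_\beta)$ in $\Lambda^2_7$, indexed by elements $\beta\in\Lambda^2_{21}$, is the linear form $(v,u)\mapsto\sum\langle y_\beta,v+[\beta,u]\rangle$ on $\Lambda^2_7\oplus\Lambda^2_7$. The next statement is modelled on the rigidity theory of tensegrity frameworks [RW81].

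**Proposition 3.1.** *There is a finite set $C=-C\subset\Omega$ with the following properties. The set $J(C)$ positively spans $\Lambda^2_7$. For each $\beta\in C$, so do the $J(\beta-\beta')$ with $\beta'\in C$ and $(\beta,\beta')$ ample. The families $J(\beta-\beta')\otimes(\delta_\beta-\delta_{\beta'})$, for ample pairs in $C$, positively span the space of families $(y_\beta)_{\beta\in C}$ with zero moment.*

*Proof.* **Step 1.** *For $\omega\in\bar\Omega$, the $J(\omega-\beta)$ with $\beta\in\Omega$ and $(\omega,\beta)$ ample positively span.*

The differences $\omega-\beta$ realise all directions in some open half-space $\{\langle n,\cdot\rangle>0\}$. The set $J^{-1}(v)$ is open and invariant in $\mathfrak{so}(6)_v$. So it meets this half-space unless $n\perp\mathfrak{so}(6)_v$, which happens only for $v$ in a proper subspace.

By compactness one finite set $C_1$ of $\beta$'s works for all $\omega$. Take it symmetric and such that $J(C_1)$ positively spans. Extend it to finite symmetric sets $C_1\subset C_2\subset\cdots$ with dense union in $\Omega$.

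**Step 2.** *If $\xi\in L^\infty(\Omega,\Lambda^2_7)$ satisfies*
$$\langle\xi(\beta)-\xi(\beta'),J(\beta-\beta')\rangle\ge0\tag{3.3}$$
*for almost all ample pairs, then $\xi(\beta)=v+[\beta,u]$ for some $v,u$.*

Call such functions trivial. They satisfy (3.3) with equality. By mollifying, assume that $\xi$ is smooth. Its derivative $M$ at a point satisfies $\langle M\beta,J(\beta)\rangle\ge0$ for all ample $\beta$. The average of this expression over an orbit vanishes, since $\Lambda^2_{21}\not\cong\Lambda^2_7$. So it vanishes identically.

Hence $M^*v\perp\mathfrak{so}(6)_v$, that is, $v\wedge M^*v=0$ in $\Lambda^3\mathbf R^7$ for all $v$. Exactness of the Koszul complex gives $M=[\,\cdot\,,u]$, where $u$ may depend on the point. Symmetry of second derivatives gives $[\beta,\partial_{\beta'}u]=[\beta',\partial_\beta u]$. Pairing with $v\in\ker\beta$ shows that $\partial_\beta u$ is parallel to $v$. So $\partial_\beta u=0$ for all $\beta$ of rank two, and $u$ is constant.

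**Step 3.** *Conclusion.*

By duality it suffices to find $n$ such that every solution of (3.3) on $C_n$ is trivial. Suppose that each $C_n$ has a non-trivial solution $\xi_n$. Subtract a trivial function so that $\xi_n|_{C_1}$ is orthogonal to the trivial functions. Step 1 and (3.3) give $|\xi_n|\le c\max_{C_1}|\xi_n|$. Normalise this maximum to be one.

Extend $\xi_n$ to $\Omega$ using nearest points. A subsequence converges weak-$*$ to some $\xi$, and converges on $C_1$ to a non-trivial $\xi_0$. By Step 2, $\xi$ is trivial. For $\beta\in C_1$ and almost all $\beta'$ with $(\beta,\beta')$ ample, we obtain $\langle\xi_0(\beta)-\xi(\beta),J(\beta-\beta')\rangle\ge0$. Step 1 gives $\xi_0=\xi|_{C_1}$, a contradiction. ∎

We call $C$ the **core**.

### 3.3 Reservoirs

**Proposition 3.2.** *For every $r_+>0$ there are an interval $I=[r_-,r_+]$ with $r_->0$ and a finite set $G=-G\subset S$, with norms in the interior of $I$, such that the following hold for all $\omega,\omega'\in S$ with norms outside the interior of $I$.*

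1. *Pairs of distinct elements of $G$ are ample, and so is $(\omega,h)$ for $h\in G$.*
2. *$G$ spans $\Lambda^2_{21}$, and $\Phi$ is interior to the cone generated by the $-h\wedge h$ in $(\Lambda^4_7)^\perp$.*
3. *The vector $|\omega|J(\omega)$, read as $0$ for $\omega=0$, is interior to the cone generated by the $J(\omega-h)$.*
4. *The vectors $\pi_7\big(\theta(\omega-h)\wedge\bar\theta(\omega'-h)\big)$, with $\omega-h$ and $\omega'-h$ transverse, span $\Lambda^2_7\otimes\mathbf C$.*

*Proof.* Choose $h_i=\epsilon_i\beta_i\in S$ such that every tail of $(\beta_i)$ is dense in $\Omega$, $|h_1|<r_+/K$, and $0<|h_{i+1}|\le|h_i|/K$. We take $G=\{\pm h_i:i\le i_0\}$. The conditions are open. By compactness it suffices to verify (2)–(4) for the whole sequence, with each of $\omega,\omega'$ either zero or of norm at least $r_+$. One then chooses $i_0$ large and $r_-$ small.

Condition (2) follows by the averaging argument of Proposition 2.1. For $\omega=0$, condition (3) holds because the $J(h_i)$ are dense in $S^6$. For $\omega\ne0$ it holds because $J$ is a submersion and $\Omega$ positively spans.

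For (4), let $0\neq\xi\in\Lambda^2_7\otimes\mathbf C$ and set
$$f(h)=\det\big(I(\omega-h)+I(\omega'-h)\big)\,\big|\langle\xi,\theta(\omega-h)\wedge\bar\theta(\omega'-h)\rangle\big|^2.$$
This function is analytic on the complement of a set of codimension three. Along an ample ray $h=-s\beta$ it tends, as $s\to\infty$, to a non-zero multiple of $|\langle\xi,J(\beta)\rangle|^2$. So it vanishes on no open set.

Now $f(\epsilon\beta)$ extends analytically to $\epsilon=0$ as a function of $(\epsilon,\beta)$ with $\beta\in\Omega$. Hence it equals $\epsilon^jf_j(\beta)+O(\epsilon^{j+1})$ with $f_j\not\equiv0$. Thus $f(h_i)\ne0$ for some $i$. ∎

Cover $X$ by open sets $U_1,\dots,U_{m_0}$ with Spin(7)–frames. Apply Proposition 3.2 repeatedly to get **reservoirs** $G_1,\dots,G_{6m_0}$ with intervals $I_n$ satisfying $K\max I_{n+1}<\min I_n$. Take $I_1$ so close to zero that, whenever $|h|\le\max I_1$, the forms $h-\beta$ with $\beta\in C$ are ample and the $J(h-\beta)$ positively span.

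Assign six consecutive reservoirs to each $U_\alpha$, and denote their union by $G^\alpha$. Elements of different reservoirs form ample pairs, regardless of the frames used. A **triple** is a choice of three reservoirs, one for each residue of $n$ modulo 3.

We shall use families $a(\omega)$ of modes of $L_{\omega-h}$ which obey the following rule:
$$\text{if }h\in G_n,\text{ then }a(\omega)=0\text{ for }|\omega|\in I_{n'}\text{ unless }n'\equiv n-1\pmod 3.\tag{3.4}$$

**Proposition 3.3.** *There is a real, symmetric, Spin(7)–invariant function $\zeta\in C_c^\infty(\Lambda^2_{21}\times\Lambda^2_{21})$, equal to one near the set of non-ample pairs in $S\times S$, with the following property. Let a triple, $\chi\in C_c^\infty(\mathbf R^8)$, $\xi\in\Lambda^2_7$ and $\delta>0$ be given. Then there are finitely many elements $h_l$ of the triple, and smooth compactly supported families $a_l(\omega),a_l'(\omega)$ of modes of $L_{\omega-h_l}$ obeying (3.4), such that*
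$$\zeta(\omega,\omega')\chi(y)\xi+i\sum_l\pi_7\big(a_l(\omega)\wedge\overline{a_l'(\omega')}\big)(y)$$
*has $C^{60}$–norm in $(\omega,\omega')$ at most $\delta(1+|y|)^{-9}$.*

*Proof.* The two norms of a non-ample pair in $S\times S$ meet at most one interval $I_{n'}$. Choose the reservoir $G_n$ of the triple with $n\equiv n'+1$, or any of the three if they meet no interval. Use a product neighbourhood of the pair which avoids the other intervals and on which Proposition 3.2(4) holds. Choose $\zeta$ supported in the union of these neighbourhoods, for each of the finitely many triples.

A partition of unity reduces us to approximating $f(\omega,\omega')\chi(y)\,\pi_7(\theta\wedge\bar\theta')$, where $\omega-h$ and $\omega'-h$ are transverse on the support of $f$. Products of modes span all expressions $p(y)e^{-Q(y)}\pi_7(\theta\wedge\bar\theta')$. Here $p$ is any polynomial, and $Q$ is a positive definite quadratic form depending smoothly on $(\omega,\omega')$.

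Expand $\chi$ in Hermite functions adapted to $Q$. This series converges in the Schwartz topology, together with all its derivatives in $(\omega,\omega')$. Truncate it. Then approximate the finitely many coefficients by sums of products of a function of $\omega$ and a function of $\omega'$. ∎

## 4 Approximate Spin(7)–instantons

### 4.1 Connections with prescribed curvature spectrum

**Definition 4.1.** A **spectral datum** is a finite family of pairs $(\omega_j,\mu_j)$, consisting of a smooth 2–form and a continuous function $\mu_j\ge0$ on $X$, which is invariant under $(\omega,\mu)\mapsto(-\omega,\mu)$. Its **form** is $-\sum\mu_j\,\omega_j\wedge\omega_j$.

An **$\eta$–realisation** of scale $k$ and density $N$ is a unitary connection on a bundle $E$ of rank at most $N(1+\max\sum\mu_j)$ with the following properties.

- With respect to the metric $k^2g$ we have $|\nabla^jF|\le\eta$ for $1\le j\le5$.
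- Each fibre splits orthogonally as $E_x=V_0\oplus V_*\oplus\bigoplus V_j$, with $\dim V_*+\sum|\dim V_j-N\mu_j(x)|\le\eta N$.
- $k^{-2}F(x)$ is within $\eta$ of a diagonal 2–form which is $0$ on $V_0$, is $\omega_j(x)$ on $V_j$, and has entries in $\bigcup[0,1]\,\omega_j(x)$ on $V_*$.

Here and below, endomorphisms are measured in the operator norm. The splitting need not be continuous in $x$.

**Proposition 4.2.** *Suppose that the form $\psi$ of a spectral datum is smooth and closed with rational class, and let $\eta>0$. For $q$ sufficiently divisible, $n$ large, and $l$ large, chosen in this order, there is an $\eta$–realisation with $k^2=2\pi qnl^2$, $N\in\mathbf N$, $\operatorname{tr}F=0$ and $[\psi(A)]=Nk^4[\psi]$.*

*Proof.* **Step 1.** *A bundle over a union of tori.*

Take a fine standard subdivision of a smooth triangulation, with vertex set $V$ and barycentric coordinates $\lambda\colon X\to\mathbf R^V$. The Whitney forms of the de Rham cochains of $\psi$ converge uniformly to $\psi$ under subdivision [Dod76]. So $\psi$ is uniformly close to the Whitney form of a rational cocycle in its class. Being closed, this form is a constant rational form $\psi_\tau$ on each 8–simplex $\tau$.

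On $\tau$, approximate the $(\omega_j,\mu_j)$ by constant rational data. We can arrange that their form is exactly $\psi_\tau$. To do so, add small forms $\pm\epsilon(e^{ab}\pm e^{cd})$ with small rational weights, where the $e^a$ are rescaled barycentric differentials. The negative squares of these forms positively span $\Lambda^4$. They will be counted as part of $V_0$.

Let $T_\tau\subset(\mathbf R/\mathbf Z)^V$ be the subtorus parallel to $\lambda(\tau)$, and set $\mathbf T=\bigcup T_\tau$. For $q$ and $N$ sufficiently divisible, the data on $\tau$ define a sum $P_\tau$ of line bundles over $T_\tau$, with curvatures $2\pi q\omega_j$ and multiplicities $N\mu_j$. Its reduced Chern character is $-\frac12q^2N\psi_\tau$ plus a form of degree eight.

These forms agree on the intersections of the tori, so they define a rational cohomology class on $\mathbf T$. The Chern character is a rational isomorphism, and $K(T_\tau)$ is torsion-free. So, after multiplying $N$ by an integer, there is $W\in K(\mathbf T)$ which restricts to $P_\tau-\operatorname{rk}P_\tau$ for every $\tau$.

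For $1\le i\le4$, fix bundles with connection $W_i^\pm$ on a neighbourhood of $\mathbf T$ which stably represent plus and minus the $i$th Adams operation of $W$. (Adams operations are similarly used to control curvature in [Gro96].)

**Step 2.** *Trading large curvature for large rank.*

Fix a compact family $\mathcal B$ of connections on $T_\tau$ which contains the trivial line bundle and the following finitely many paths. Here $L$ runs through the summands of $P_\tau$, and endpoints are understood up to isomorphism and trivial summands.

- For $i\le4$, a path from $L^i\oplus L'$ to the trivial connection, for some complement $L'$.
- A path from $L^5\oplus10L^3\oplus5L$ to $5L^4\oplus10L^2\oplus\mathbf C$. This exists because $(L-1)^5=0$ in $K(T_\tau)$.
- Paths from $W_i^+$ to $\bigoplus_LL^i$, and from $W_i^-\oplus\bigoplus_LL^i$ to the trivial connection.

Given $n$, consider direct sums of connections $L^j\otimes B$ with $0\le j\le n$ and $B\in\mathcal B$. Modulo isomorphisms, trivial summands, and paths of such sums, they form a commutative monoid.

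The classes $[L^i]$ with $i\le4$ are invertible. Tensor the second path with $L^j$. By induction, all $[L^j]$ with $j\le n$ are invertible, and $j\mapsto[L^j]$ has vanishing fifth difference. Therefore $[L^n]=\sum_{i=0}^4a_i[L^i]$, where the integers $a_i$ satisfy $\sum a_ip(i)=p(n)$ for polynomials of degree at most four. It follows that
$$W(n):=\bigoplus_{i=1}^4|a_i|\,W_i^{\operatorname{sign}a_i}\oplus(\text{trivial})$$
is joined over each $T_\tau$, by such a path, to $\bigoplus_LL^n\oplus(\text{trivial})$. Also, $\mathrm{ch}_2W(n)=n^2\mathrm{ch}_2W$.

**Step 3.** *Pulling back to $X$.*

Let $\mathcal U$ be a neighbourhood of the 7–skeleton. Choose a smooth partition of unity $\lambda'\colon X\to\mathbf R^V$, subordinate to the open stars, which equals $\lambda$ outside a smaller neighbourhood. Truncating and mollifying $\lambda$ gives such a $\lambda'$ with a Lipschitz constant independent of $\mathcal U$.

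Pull back $W(n)$ by $l\lambda'\colon X\to\mathbf T$. In each simplex, insert the path of Step 2 along a collar in $\mathcal U$ on which $\lambda'=\lambda$. The resulting connection has $[\psi(A)]=Nk^4[\psi]$. Outside $\mathcal U$ it is a sum of a trivial bundle and line bundles with the required curvatures and multiplicities.

Inside $\mathcal U$, the form $k^{-2}F$ is within $c/n+o(1)$ of a diagonal form whose entries lie on the segments from $0$ to the constant forms of Step 1. Here $o(1)$ refers to $l\to\infty$, and $c$ depends neither on $n$ nor on $\mathcal U$. The same bound holds for the derivatives of $F$ in the metric $k^2g$, because $L^j$ has constant central curvature. Fix $n$ large.

**Step 4.** *Making the transition region negligible.*

Let $R$ be the rank of $W(n)$, and let $R'$ be the maximal rank of the $P_\tau$. Take $N_1\gg R/\eta$ generic diffeomorphisms close to the identity. No point lies on more than eight of the displaced 7–skeleta. If $\mathcal U$ is thin enough, the same is true of the displaced copies of $\bar{\mathcal U}$. Sum the $N_1$ pulled-back connections.

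At every point, the trivial summands of Step 3 have total rank at least $(N_1-8)(R-R')$. By general position there are $(N_1-8)(R-R')-8$ global orthonormal sections taking values in these summands, chosen independently of $l$. Pass to their orthogonal complement. This preserves the Chern classes and changes $F$ by a term bounded independently of $l$.

The new rank is at most $N_1R'+8R+8$, and $\dim V_*\le8R$. For $l$ large we obtain an $\eta$–realisation of density $N_1N$. Adding the complex conjugate connection achieves $\operatorname{tr}F=0$. ∎

### 4.2 The approximate solutions

From now until the end of Section 6, $\psi$ is as in Theorem 1.1. Choose a partition of unity $\varphi_\alpha$ subordinate to $(U_\alpha)$. Choose cut-off functions $\varphi_\alpha'$ supported in $U_\alpha$ and equal to one on $\operatorname{supp}\varphi_\alpha$. The frame on $U_\alpha$ turns elements of $C\cup G^\alpha$ into 2–forms.

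Let $\nu_0,\mu_0$ be large constants, to be fixed in Section 5.3, and let $\kappa>0$ be small. Define
$$\nu(\omega)=-\nu_0|\omega|J(\omega)\ \text{ on }S,\qquad\nu=0\ \text{ elsewhere}.$$

The **heavy points** at $x$ are $0$ and the $h\in G^\alpha$ with $x\in\operatorname{supp}\varphi'_\alpha$. Put $\kappa_0=\kappa$, and $\kappa_h=\kappa^{10}$ for $h\ne0$. Let $\chi_h(x,\omega)$ be a cut-off function equal to one for $|\omega-h|\le\kappa_h$ and zero for $|\omega-h|\ge2\kappa_h$, multiplied by $\varphi_\alpha'(x)$ if $h\in G^\alpha$. Set $\ell=1-\sum_h\chi_h$.

**Proposition 4.3.** *There is a rational $M>0$, independent of $\kappa$, with the following property. For all small $t>0$ there are $k\ge t^{-3}$ with $k^2\in2\pi\mathbf N$, an integer $N$, and a unitary connection $A$ on a bundle $E$ such that the following hold in the metric $k^2g$.*

1. *$|\nabla^jF|\le t^3$ for $1\le j\le5$. At each $x$ there is a diagonal 2–form $F_x=\sum\omega\,\Pi_\omega$, with eigenvalues $\omega\in\Lambda^2_{21}$ lying in $S$ or of norm at most $\kappa$, such that*
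$$F(x)=F_x+O(t^2),\qquad|t^{-2}\pi_7F(x)-\nu(F_x)|\le\nu_0\kappa+O(t).$$
2. *$\operatorname{rk}E\le c\kappa^{-2}N$ with $c$ independent of $\kappa$, and $\operatorname{rk}\ell(x,F_x)\le(\#C+1)N$. If $\varphi_\alpha(x)\ge1/m_0$, then, in the frame of $U_\alpha$, each $\beta\in C$ has multiplicity at least $N/2m_0$ and each $h\in G^\alpha$ has multiplicity at least $\mu_0N/2m_0$.*
3. *$\operatorname{tr}F=0$, and $\pi_7\psi(A)=\pi_7d\gamma$ with $\|\gamma\|_{C^2}\le t^3N$.*

*Moreover, $\psi(A)/Nk^4$ represents $M[\psi]$, and converges to $M\psi$ uniformly with respect to $g$ as $t\to0$.*

*Proof.* Let $\Phi'$ be a harmonic form close to $\Phi$ with rational class. It has no $\Lambda^4_7$–component.

The first spectral datum consists of the pairs
$$\big(\varphi_\alpha'\cdot(\omega+t^2\nu(\omega)),\ \varphi_\alpha\mu_{\alpha,\omega}\big),\qquad\omega\in C\cup G^\alpha,$$
with $\mu_{\alpha,\omega}=1$ on $C$ and $\mu_{\alpha,\omega}\ge\mu_0$ on $G^\alpha$. By (2.1), the squares of these forms lie in $(\Lambda^4_7)^\perp$. By Proposition 3.2(2), we can choose bounded functions $\mu_{\alpha,\omega}$ so that the datum has form $M_0\Phi'$, for a fixed large rational $M_0$.

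Choose $M$ so that $M\psi-M_0\Phi'$ is strictly positive. Using a partition of unity, write it as the form of a datum $(\omega_j,\mu_j)$ with $\omega_j\in\Omega^2_{21}$ and $|\omega_j|\le1$. The second datum is $(\kappa\omega_j,\kappa^{-2}\mu_j)$.

Let $A_1,A_2$ be $\eta$–realisations of the two data, with the same $k$ and $N$. For $\eta$ small, their sum has all the required properties except the second half of (3).

To achieve this, take a finite-dimensional family of diffeomorphisms $f_s$ with $f_0=\mathrm{id}$ such that $s\mapsto f_s(x)$ is a submersion for every $x$. Average $f_s^*\psi(A_i)/Nk^4$ against a smooth probability density concentrated near $s=0$, and call the result $\psi_i$. The averaging operator is smoothing. Choosing first the density and then $\eta$, we can make $\psi_1$ and $\psi_2$ arbitrarily $C^{12}$–close to $M_0\Phi'$ and $M\psi-M_0\Phi'$, uniformly in $k$.

Consider the equation $\pi_7(f^*\psi_1+\psi_2)=0$ for $f=\exp(d^*u)$ with $u\in\Omega^2_7$. The linearisation of $u\mapsto\pi_7f^*\Phi$ is a non-zero multiple of $(\Delta u)\cdot\Phi$, and so is invertible. This remains true for $\Phi'$. The implicit function theorem gives a solution $f$ which is $C^8$–close to the identity.

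With $k$ now fixed, replace $f$ by a smooth approximation and the averages by finite averages. The equation then holds up to an arbitrarily small error. Since $\pi_7dd^*$ is invertible, this error is $\pi_7d$ of an arbitrarily small form. Let $A$ be the direct sum of the corresponding pullbacks of $A_1$ and $A_2$. Densities add under direct sums, and all the diffeomorphisms are close to the identity. So the other properties persist. ∎

## 5 Linear and quadratic analysis

**Convention.** We use the metric $k^2g$. The constants $\nu_0,\mu_0$ are fixed first, then $\kappa$, and $t$ is chosen last. The symbols $o(1)$ and $O(t^j)$ refer to $t\to0$ with everything else fixed, and "bounded" means bounded independently of $t$. A **source** is a section of $\Lambda^2_7$ with values in the Hermitian endomorphisms of $E$.

### 5.1 Comparison with the flat model

The **model at $p$** is the sum of the bundles $L_\omega\otimes\operatorname{im}\Pi_\omega$ over $T_pX$ determined by $F_p$. In normal coordinates $y$ and radial gauge, the metric and $A$ differ from the model by $O(t^2)$ times a polynomial in $|y|$. The same holds for their first four derivatives. We transplant sections of Gaussian decay to $X$ by cutting them off at radius $1/t$.

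Let $H_T=e^{-TDD^*}$. Parallel transport preserves the operator norm. So, for fixed $T$, the Feynman–Kac formula gives Gaussian bounds for $H_T$ which are independent of the rank. By Duhamel's formula, $H_T$ agrees with the model heat operator up to $o(1)$ times a Gaussian. Schauder estimates are also independent of the rank, as one sees by applying them to the scalar functions $\langle sv,v'\rangle$ in a local gauge.

For a function $f(\omega,\omega')$ write $f[Y]=\sum f(\omega,\omega')\Pi_\omega Y\Pi_{\omega'}$. Expansion in a Fourier series gives
$$\|f[Y]\|\le c\|f\|_{C^{60}}\|Y\|,\qquad\Big\|\sum_if(p_i,\cdot,\cdot)[Y_i]\Big\|\le c\|f\|_{C^{60}}\Big\|\sum_iY_i\Big\|.\tag{5.1}$$
In the second estimate $Y_i\ge0$, the $p_i$ lie in the unit ball of $\mathbf R^8$, and the norm of $f$ is taken in all variables.

The same expansion shows that $f[Y]$ and $f(F_x)$ change by $O(t^2)$ if $F_x$ is replaced by $F_p$ at bounded distance. Replacing $F_x$ by $\pi_{21}F$ in the exponentials yields a smooth version of $f(F_x)$ whose derivatives are $o(1)$. We pass between these versions without comment.

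A source is **$\delta$–negligible** if it is a finite sum of bounded measurable sources $s_i$ with $\sum\|H_{T_i}s_i\|_{L^\infty}\le\delta+o(1)$, for some $T_i\ge0$ independent of $t$. The following bounded sources are $\delta$–negligible for every $\delta>0$.

- **Ample sources.** These satisfy $s=f[s]+o(1)$ for a smooth $f$ compactly supported in the set of ample pairs. This follows from (3.2) and (5.1).
- **Balanced sources.** These are sums $\sum_ps_p$ over a uniformly separated set of points, where $s_p$ has uniform Gaussian decay and, in the model at $p$, commutes with $F_p$ and has integral zero. The model heat flow of $s_p$ is Euclidean, so $\|H_Ts\|_{L^\infty}=O(T^{-1/2})+o(1)$.

### 5.2 The Chern–Weil constraint

For a source $s$, define a section $\mathfrak m(s)$ of $\Lambda^2_7\oplus\Lambda^2_7$ by
$$\langle\mathfrak m(s),(v,u)\rangle=N^{-1}\operatorname{tr}\langle s,v+[\pi_{21}F,u]\rangle .$$
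These fourteen components are tied to the Chern–Weil forms and need separate treatment. Define $\mathfrak d\colon\Omega^1\oplus\Omega^3\to\Omega^2_7\oplus\Omega^2_7$ and $\mathfrak j$ by
$$\langle\mathfrak d(\gamma_1,\gamma_3),(v,u)\rangle=\langle d\gamma_1,v\rangle+\tfrac18\langle d\gamma_3,u\cdot\Phi\rangle,\qquad\mathfrak ja=N^{-1}(\operatorname{tr}a,\ 2\operatorname{tr}a\wedge F).$$
Polarising (2.1) and using the Bianchi identity gives
$$\mathfrak d\mathfrak ja=\mathfrak m(Da)+O(t^2)\|a\|_{C^{1,1/2}}\quad\text{in }C^{0,1/2}.\tag{5.2}$$
The operator $\mathfrak d$ commutes with $\Delta$. Rescaling its adjoint on each summand gives $\mathfrak d'$ with $\mathfrak d\mathfrak d'=\Delta$.

Let $\chi_G=\sum_{h\ne0}\chi_h$. Apply the function $\omega\mapsto\chi_G(x,\omega)(v+[\omega,u])$ to the curvature. By Propositions 3.2(2) and 4.3(2), the composition of this bundle map with $\mathfrak m$ is uniformly positive definite. Normalising it gives a bundle map $\sigma$ from $\Lambda^2_7\oplus\Lambda^2_7$ to sources with
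$$\mathfrak m\sigma=\mathrm{id},\qquad\nabla\sigma=o(1),\qquad[F,\sigma]=o(1).$$
Its norm is bounded independently of $\kappa$.

In the same way, $\mathfrak j$ has a bounded pointwise right inverse $\mathfrak j^{-1}$ whose derivatives are $o(1)$. To construct it, use $\chi_G$ times affine functions of $\omega$ with coefficients in $\Lambda^1$, and note that $\Lambda^1\wedge\Lambda^2_{21}=\Lambda^3$. Indeed, a 3–form orthogonal to this space has all its contractions in $\Lambda^2_7$. They are degenerate, hence zero.

**Proposition 5.1.** *For every $\delta>0$ there are bounded linear maps which assign to $\gamma\in C^{1,1/2}(\Lambda^1\oplus\Lambda^3)$ a Hermitian 1–form $a'\in C^{1,1/2}$ and a section $w'\in C^{0,1/2}$ such that*
$$\mathfrak d\mathfrak ja'=\mathfrak d\gamma,\qquad\|Da'-\sigma(w')\|_{C^{0,1/2}}\le(\delta+o(1))\|\gamma\|_{C^{1,1/2}}.$$

*Proof.* Let $\|\gamma\|_{C^{1,1/2}}=1$ and $\mathcal G_T=\int_0^Te^{-\tau\Delta}d\tau$. Set
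$$a_1=4D^*\sigma(\mathcal G_T\mathfrak d\gamma),\qquad w'=\mathfrak d(\gamma-e^{-T\Delta}\gamma).$$
The Weitzenböck formula gives $Da_1=\sigma(w')+o(1)$. By (5.2), the form $\gamma'=\gamma-e^{-T\Delta}\gamma-\mathfrak ja_1$ satisfies $\mathfrak d\gamma'=o(1)$.

Up to $o(1)$, $\gamma'$ is the divergence of a tensor bounded by a constant $c(T)$. Hence $\|e^{-T'\Delta}\gamma'\|_{C^{1,1/2}}\le c(T)/\sqrt{T'}+o(1)$. The form
$$\gamma''=e^{-T\Delta}\gamma+e^{-T'\Delta}\gamma'+\mathfrak d'\mathcal G_{T'}\mathfrak d\gamma'$$
satisfies $\mathfrak d\gamma''=\mathfrak d(\gamma-\mathfrak ja_1)$ exactly, and
$$\|\nabla\gamma''\|_{C^{0,1/2}}\le c/\sqrt T+c(T)/\sqrt{T'}+o(1).$$
Take $a'=a_1+\mathfrak j^{-1}\gamma''$ with $T'\gg T\gg1$. ∎

### 5.3 Solving the quadratic problem

We need one fact about matrices. Hastings' theorem on random unitaries [Has07] gives constants $d$ and $c$, and for every $n$ matrices $U_1,\dots,U_d\in\mathrm U(n)$, such that
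$$\|Y\|_2\le c\max_j\|U_jYU_j^*-Y\|_2\quad\text{whenever }\operatorname{tr}Y=0.\tag{5.3}$$
Here $\|\cdot\|_p$ is the Schatten norm.

**Lemma 5.2.** *Every traceless Hermitian $Y$ equals $\sum_j(U_jX_jU_j^*-X_j)$, where the $X_j$ are Hermitian, depend continuously on $Y$, and satisfy $\|X_j\|\le c\|Y\|$ with $c$ independent of $n$.*

*Proof.* By duality and Michael's selection theorem, it suffices to prove (5.3) for Hermitian $Y$ in the trace norm. The following argument also appears in [Tra26]. By [Ric15], the map $Y\mapsto\operatorname{sign}(Y)|Y|^{1/2}$ is $\frac12$–Hölder from $\|\cdot\|_1$ to $\|\cdot\|_2$ on bounded sets. Its inverse is Lipschitz on bounded sets, and both constants are independent of $n$.

If $\|Y\|_1=1$ and all $\|U_jYU_j^*-Y\|_1\le\epsilon$, it follows from (5.3) that $Y$ is within $c\sqrt\epsilon$ of a scalar. Since $Y$ is traceless, $\epsilon$ is bounded below. ∎

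The next proposition is the main step in the proof of Theorem 1.1.

**Proposition 5.3.** *For suitable $\nu_0,\mu_0,\kappa$ and all small $t$, one can assign to each source $e$ with $\|e\|_{C^{0,1/2}}\le1$ Hermitian 1–forms $B,a$ and a section $w$, bounded in $C^3$, $C^{1,1/2}$ and $C^1$ respectively, such that*
$$\|e+t^{-2}\pi_7F+q(B)+Da-\sigma(w)\|_{C^{0,1/2}}\le\tfrac12 .$$
*Moreover, $DB$, $d_A^*B$ and $\mathfrak jB$ are $O(t^2)$ in $C^2$. The assignment is continuous when the Hölder exponent $\frac12$ is replaced by $\frac14$.*

*Proof.* The form $B$ will be a sum of transplanted modes between distinct eigenspaces, plus their adjoints. In the model, $D$, $d^*$ and $\mathfrak j$ annihilate each such term. This gives the second assertion. All choices below are continuous in $e$. Fix a small $\delta>0$. Constants $c$ do not depend on $\kappa$.

Set $L=\kappa^{-2/5}$ and $R=\kappa^{-1/10}$. Divide $X$ into the Voronoi cells $Z$ of a maximal $L$–separated set of centres $z$. In each $B_{L/4}(z)$ choose at least $\kappa^{-12/5}/c$ points which are $R$–separated, and call them **sites**. Share the sites of a cell equally among the heavy points occurring on it and the core. Each then has far more than $\kappa^{-2}$ sites.

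**Step 1.** *There is $B_1$ such that, modulo a $c\delta$–negligible source,*
$$e+t^{-2}\pi_7F+q(B_1)=\sum_hs_h .$$
*Here $s_h$ acts only on the eigenspaces within $3\kappa_h$ of the heavy point $h$, and is bounded independently of $\kappa$.*

With $\ell=\ell(x,F_x)$, write
$$e=(1-\ell)e(1-\ell)+e'+e'^*,\qquad e'=\ell e(1-\ell/2).$$
For $\kappa$ small, $(1-\zeta)[e'+e'^*]$ is ample. It remains to cancel $\zeta[e'+e'^*]$ and $\nu(F_x)$.

Choose a net of points $p$, of fixed small mesh, with a uniform partition of unity $\chi_p$ such that $e'=\sum\chi_p\,e'(p)+O(\delta)$. For each $p$ choose $\alpha$ with $\varphi_\alpha(p)\ge1/m_0$, and a triple in $G^\alpha$. There is at most one site within $R/3$ of $p$. We require that the triple does not contain the heavy point to which this site belongs. This is possible because each residue occurs twice.

Let $W_p$ be the image of $\ell(p,F_p)$. Write $e'(p)=\sum_{r=1}^7\xi_r\otimes Y_r$ with $Y_r\colon E_p\to W_p$. Apply Proposition 3.3 to $\chi_p$ and each $-\xi_r$, and concatenate the resulting lists. The $\chi_p$ range in a compact family, so finitely many lists suffice for all $p$. Set
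$$b_p=\sum_l\big(\lambda\,a_l(F_p)+\lambda^{-1}a_l'(F_p)Y_l^*\big)\iota_l^*.$$
Here $Y_l$ is the $Y_r$ belonging to the index $l$, and the $\iota_l$ are isometric embeddings of $W_p$ into the $h_l$–eigenspaces, with orthogonal images. By (5.1),
$$-i\pi_7(b_p\wedge b_p^*)=-\chi_p\,\zeta[e'(p)+e'(p)^*]-i\lambda^2\sum_l\pi_7(a_l\wedge\bar a_l)(F_p)\,\Pi_{W_p}+\text{error}.$$
For sufficiently accurate lists and large $\lambda$, the errors sum over $p$ to at most $\delta$.

Next we balance the $\lambda^2$–term against $\nu$. For each eigenvalue $\omega$ on $W_p$, choose a reservoir of the triple permitted by (3.4). By Proposition 3.2(3), if $\nu_0$ is large, there are bounded numbers $z_h(\omega)\ge1$, indexed by this reservoir, with
$$\sum_hz_h(\omega)J(\omega-h)-i\lambda^2\sum_l\int\pi_7(a_l\wedge\bar a_l)(\omega)+\nu(\omega)\int\chi_p=0.$$
Put $z_h(\omega)=0$ for the other $h$. Add to $b_p$ the terms $z_h(F_p)^{1/2}\vartheta_{F_p-h}\,\iota_h^*$, using further orthogonal embeddings. Their contributions, the $\lambda^2$–terms, and $\sum_p\chi_p\nu(F_p)\Pi_{W_p}$ together form a balanced source.

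Choose $R_0$ so large that all products of terms centred more than $R_0$ apart sum to at most $\delta$. Choose the embeddings successively, so that those centred within $R_0$ of each other have orthogonal images after parallel transport. Since $\dim W_p\le(\#C+1)N$, this is possible if $\mu_0$ is large. This fixes $\nu_0$ and $\mu_0$, independently of $\kappa$. The model curvature is scalar on each image, so orthogonality persists up to $o(1)$ along other paths of bounded length.

Set $b=\sum b_p$ and $B_1=b+b^*$. We have accounted for $b\wedge b^*$.

The term $b\wedge b$ is ample. Indeed, suppose that its right factor starts in $G_n$ and its left factor starts in $G_{n'}$. By (3.4) the product is $o(1)$ unless $n'\equiv n-1$. In that case (3.4) shows that the left factor ends at eigenvalues with norm outside $I_n$. The same applies to $b^*\wedge b^*$.

The remaining terms are $b^*\wedge b$, $(1-\ell)e(1-\ell)$, and the rest of $\nu(F_x)$. Up to $o(1)$, they act only on eigenspaces near heavy points. Their blocks between distinct heavy points are ample. Their diagonal blocks are the $s_h$.

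**Step 2.** *Transferring the $s_h$ to the core.*

Work in the model at the centre $z$ of a cell $Z$. Choose $\alpha$ with $\varphi_\alpha(z)\ge1/m_0$. For $\beta\in C$, choose a subspace $V_\beta\cong\mathbf C^n$ of the $\beta$–eigenspace, where $n=\lceil N/2m_0\rceil$. Let $E_h$ be the sum of the eigenspaces within $4\kappa_h$ of $h$. Write
$$\vartheta_\beta(y;p)=e^{i\beta(p,y)/2}\vartheta_\beta(y-p)$$
for the magnetic translate of $\vartheta_\beta$. It is again annihilated by $D$ and $d^*$.

Let $Y\in\Lambda^2_7\otimes\operatorname{Herm}(E_h)$. Since the $J(h-\beta)$ positively span, we can write
$$Y=\sum_{\beta\in C}J(h-\beta)\otimes X_\beta,\qquad1\le X_\beta\le c(1+\|Y\|).$$
For each $\beta$ choose at most $c\kappa^{-2}$ partial isometries $\iota_j\colon V_\beta\to E_h$ with $\sum\iota_j\iota_j^*=1$. At distinct sites $p_j$ belonging to $h$, place the **packets**
$$\vartheta_{F_z-\beta}(\,\cdot\,;p_j)\,X_\beta^{1/2}\iota_j$$
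together with their adjoints. Under $q$, each packet produces one source on $E_h$ and one on $V_\beta$.

Let $T=1/\kappa_h$. Let $f_x(p,\omega,\omega')$ be the value at $x$ and time $T$ of the model heat flow of
$$-i\pi_7\big(\vartheta_{\omega-\beta}(\cdot;p)\wedge\bar\vartheta_{\omega'-\beta}(\cdot;p)\big).$$
Use $p/L$, $(\omega-h)/\kappa_h$ and $(\omega'-h)/\kappa_h$ as variables. The initial datum is a Gaussian of width $O(1)$ about $p$, with integral $J(h-\beta)+O(L\kappa_h)$. By (3.1), the heat kernel varies on the scale $\sqrt T\gg L$. Hence
$$\|f_x-K_T(x,0;\omega-\omega')J(h-\beta)\|_{C^{60}}\le cL\sqrt{\kappa_h}\;T^{-4}e^{-|x|^2/cT}.$$

Apply the second estimate in (5.1) to the matrices $X_\beta^{1/2}\iota_j\iota_j^*X_\beta^{1/2}$, whose sum is $X_\beta$. The heat flow of the total source on $E_h$ is therefore
$$K_T(x,0;\cdot)[Y]+O\big(L\sqrt{\kappa_h}\,(1+\|Y\|)\,T^{-4}e^{-|x|^2/cT}\big).\tag{5.4}$$
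No factor counting the packets appears. The same formula holds for any source $s$ on $E_h$ which is supported in $Z$ and has integral $Y$, with $L^8\|s\|_{L^\infty}$ in place of $1+\|Y\|$.

Take $Y=-\int_Zs_h$, compressed to $E_h$; the compression changes it by $o(1)$. Summing (5.4) over the cells shows that the $s_h$ are cancelled modulo a $c\kappa^{1/10}$–negligible source. The sources created on the $V_\beta$ have integrals $Y_\beta$. Write the moment of $(\operatorname{tr}Y_\beta)$ as $N\operatorname{vol}(Z)\,w_Z$. Then $|w_Z|\le c\kappa^{-2}$.

Repeat the construction at new sites, for $h\ne0$, with $Y=\operatorname{vol}(Z)\,\sigma(w_Z)|_{E_h}$. Let $w_0$ be the section equal to $w_Z$ on $Z$. On the $E_h$ the new packets produce $\sigma(w_0)$, modulo a $c\kappa^{2}$–negligible source. Since
$$\langle J(h-\beta),v+[\beta,u]\rangle=\langle J(h-\beta),v+[h,u]\rangle$$
and $\mathfrak m\sigma=\mathrm{id}$, they change the moment on the core by $-N\operatorname{vol}(Z)(w_Z+O(\kappa^6))$. The total moment on the core is now $O(\kappa^6)N\operatorname{vol}(Z)$.

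**Step 3.** *Cancelling the source on the core.*

Discard scalar sources of size $O(\kappa^6)$ on $Z$ to make the moment exactly zero. For every ample pair $(\beta,\beta')$ in $C$ and every $U\in\{1,U_1,\dots,U_d\}$, place a packet
$$\vartheta_{\beta-\beta'}(\,\cdot\,;p)\,UX^{1/2}\colon V_{\beta'}\to V_\beta,$$
together with its adjoint, at a new site $p$. Its source has integral $J(\beta-\beta')\otimes UXU^*$ on $V_\beta$ and $-J(\beta-\beta')\otimes X$ on $V_{\beta'}$.

These integrals are linear in the matrices $X$. Taking $X_j$ for $U_j$ and $-\sum X_j$ for $U=1$, Lemma 5.2 produces any traceless value on any $V_\beta$. By Proposition 3.1, scalar $X$'s produce any scalar values with zero moment. That proposition also provides positive scalar $X$'s whose total contribution is zero, and we add a large multiple of these.

Thus we can cancel the integrals on all $V_\beta$ with $1\le X\le\kappa^{-c}$. The total source on the core is then balanced.

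**Step 4.** *Cross terms and conclusion.*

Let $B$ be the sum of $B_1$, all packets, and their adjoints. The amplitudes and the numbers of packets per cell are polynomial in $1/\kappa$. So products of a packet with terms centred at least $R/3$ away sum to $O(\kappa^{-c}e^{-R^2/c})$, which tends to zero with $\kappa$.

Consider a packet and a term of $b_p$ with $p$ closer than $R/3$ to its site. This term starts in an $h'$–eigenspace which the packet does not touch, by our choice of triple. The products which pass through this eigenspace are $o(1)$. The others have $h'$ on one side, and the core or another heavy point on the other side. They are ample.

Fix $\kappa$ small and put $s=e+t^{-2}\pi_7F+q(B)$. We have shown that $s-\sigma(w_0)=\sum s_i$ is $c\delta$–negligible, with $c$ independent of $\delta$. Set
$$a=-D^*\Big(\int_0^1H_\tau s\,d\tau+\sum_i\int_1^{1+T_i}H_\tau s_i\,d\tau\Big),\qquad w=e^{-\Delta/4}w_0.$$
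Schauder estimates bound $a$ in $C^{1,1/2}$, and
$$s+Da=H_1\sigma(w_0)+H_1\sum_iH_{T_i}s_i .$$
The operator $H_1$ is bounded from $L^\infty$ to $C^1$, and $H_1\sigma(w_0)=\sigma(w)+o(1)$. The proposition follows for $\delta$ small. ∎

## 6 Conclusion of the proof of Theorem 1.1

**Step 1.** *Existence.*

Let $\|e\|_{C^{0,1/2}}\le1$ and $\|\gamma\|_{C^{1,1/2}}\le\Gamma$. Take $B,a,w$ from Proposition 5.3, and $a',w'$ from Proposition 5.1 with $\delta=1/4\Gamma$. Set
$$\mathsf B=tB+t^2(a+a'),\qquad A'=A-i\mathsf B.$$
For $t$ small, the curvature $F'$ of $A'$ satisfies
$$t^{-2}\pi_7F'=\sigma(w+w')-e+r(e,\gamma),\qquad\|r(e,\gamma)\|_{C^{0,1/2}}\le1.\tag{6.1}$$

Define $\mathfrak m'$ like $\mathfrak m$, with $F'$ in place of $F$. By (2.1),
$$N\langle\mathfrak m'(\pi_7F'),(v,u)\rangle=\langle\operatorname{tr}F',v\rangle+\tfrac18\langle\operatorname{tr}F'\wedge F',u\cdot\Phi\rangle .$$
The Chern–Simons formula reads
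$$\operatorname{tr}F'\wedge F'-\operatorname{tr}F\wedge F=d\operatorname{tr}\big(2\mathsf B\wedge F+\mathsf B\wedge d_A\mathsf B-\tfrac{2i}3\mathsf B^3\big).$$
Together with Proposition 4.3(3) and $\mathfrak d\mathfrak ja'=\mathfrak d\gamma$, it gives
$$t^{-2}\mathfrak m'(\pi_7F')=\mathfrak d\big(\gamma-\rho(e,\gamma)\big).\tag{6.2}$$
Here $\rho$ and $d\rho$ are bounded in $C^{0,1/2}$ by $c+o(1)$, with $c$ independent of $\Gamma$. Replace $\rho$ by $e^{-\Delta}\rho+\mathfrak d'\mathcal G_1\mathfrak d\rho$. This does not change $\mathfrak d\rho$, and gives a bound of the same kind in $C^{1,1/2}$. Choose $\Gamma$ larger than this bound.

For $t$ small, $(e,\gamma)\mapsto(r,\rho)$ maps the product of the two balls to itself. This product is compact and convex in $C^{0,1/4}\times C^{1,1/4}$, where the map is continuous. Schauder's theorem gives a fixed point.

At the fixed point, (6.1) and (6.2) say that $\pi_7F'=t^2\sigma(w+w')$ and $\mathfrak m'(\pi_7F')=0$. Since $F'-F=O(t)$, we have $\mathfrak m'\sigma=\mathrm{id}+O(t)$. Therefore $w+w'=0$, and $A'$ is a Spin(7)–instanton. By elliptic regularity it is smooth after a gauge transformation.

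The form $\operatorname{tr}F'$ is exact and lies in $\Omega^2_{21}$, so it vanishes. As $X$ is simply connected, $A'$ is an SU($r$)–connection. Put $m=MNk^4/8\pi^2$, which is rational and tends to infinity as $t\to0$. The assertions about $c_2(E)$ and $c_2(A')$ follow from Proposition 4.3, since $F'-F=O(t)$ and $\operatorname{rk}E/N$ is bounded.

**Step 2.** *Irreducibility.*

Suppose that $\xi$ is a traceless Hermitian $A'$–parallel endomorphism with $\|\xi\|_2=1$. We measure expressions involving $\xi$ in the norm $\|\cdot\|_2$. We have
$$\nabla_A\xi=i[\mathsf B,\xi],\qquad\nabla_A^*\nabla_A\xi=O(t^2),\qquad[F,\xi]=O(t).$$
Thus $\upsilon=t^{-1}[F,\xi]$ is bounded and $\nabla_A^*\nabla_A\upsilon=O(t)$. Integrating by parts shows that $|\nabla_A\upsilon|^2$ has mean $O(t)$ over $X$.

Now $\nabla_A\upsilon=i[[F,B],\xi]+O(t)$. So $[[F,B],\xi]=o(1)$ on $B_{L/3}(z)$ for some centre $z$, first in $L^2$ and then uniformly by the derivative bounds. The blocks of $B$ stay away from $\omega=\omega'$, so a smooth multiplier as in (5.1) recovers $B$ from $[F,B]$. Hence $[B,\xi]=o(1)$ on this ball. Up to $o(1)$, $\xi$ is constant there in radial gauge and commutes with $F_z$.

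Write $\epsilon$ for any quantity of size $O(\kappa^{-c}e^{-R^2/c})+o(1)$. Evaluate the appropriate block of $B$ at each site. This shows that $\xi$ commutes up to $\epsilon$ with the matrices $UX^{1/2}$ and $X_\beta^{1/2}\iota_j$ of all packets in this cell.

Since $1\le X\le\kappa^{-c}$, it also commutes up to $\epsilon$ with the polar parts $U$. Fix $\beta\in C$. By (5.3) there is a real number $\tau$ such that $\xi-\tau$ is $\epsilon$ on $V_\beta$. Since $X_\beta\ge1$ and $\sum\iota_j\iota_j^*=1$, it is also $\epsilon$ on every $E_h$.

Finally, take a net point $p$ near $z$, and the embeddings $\iota_h$ used for balancing. Then $(\xi-\tau)B(p)\iota_h=\epsilon$. Up to $\epsilon$, the map $B(p)\iota_h$ is the sum of $z_h(F_p)^{1/2}\vartheta_{F_p-h}(0)\Pi_{W_p}$, a term with values in the $E_{h'}$, and the tails of terms centred beyond $R_0$. For each eigenvalue on $W_p$, some $z_h$ is at least one. If $R_0$ was chosen large enough, it follows that
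$$\|(\xi-\tau)\Pi_{W_p}\|_2\le\tfrac12\|\xi-\tau\|_2+\epsilon .$$
The complement of $W_p$ lies in $\bigoplus E_h$ up to $o(1)$. So $\|\xi-\tau\|_2\le\epsilon$. For small $\kappa$ and $t$, this contradicts $\|\xi-\tau\|_2\ge1$. ∎

*Proof of Corollary 1.2.* Harmonic 4–forms have no $\Lambda^4_7$–component. So the classes of closed strictly positive forms make up an open convex cone $\mathcal C_0$, which contains $[\Phi]$. Theorem 1.1 gives $\mathcal C_0\subset\mathcal C$. For an instanton $A$ and $\epsilon>0$, the form $c_2(A)+\epsilon\Phi$ is strictly positive, so $\mathcal C\subset\bar{\mathcal C}_0$. Hence $\mathcal C_0$ is the interior of $\mathcal C$. The last assertion is Theorem 1.1. ∎

## 7 Proof of Theorem 1.3

It suffices to write the current $\delta_Q$ as a limit of smooth closed strictly positive forms. Adding small harmonic forms makes their classes rational, and then Theorem 1.1 applies. Wedging with $\Phi$ gives the statement about energy.

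Near $Q$, extend the splitting into the tangent space $T$ and the normal space $N$ by radial parallel transport. Write
$$\Phi=\mathrm{vol}_T+\mathrm{vol}_N+\Phi_2,\qquad\Phi_2=-\sum_{i=1}^3\omega_i\wedge\mu_i,$$
where $(\omega_i)$ and $(\mu_i)$ are standard bases of $\Lambda^+T$ and $\Lambda^+N$. The space $\Lambda^-N$ and the forms $\omega_i+\mu_i$ lie in $\Lambda^2_{21}$.

**Proposition 7.1.** *If $H$ is a symmetric endomorphism of $N$ with $\operatorname{tr}H<0$, then $c\,\mathrm{vol}_N-H\cdot\Phi$ is strictly positive for large $c$.*

*Proof.* We have $-H\cdot\Phi=|\operatorname{tr}H|(\mathrm{vol}_N+\frac12\Phi_2+\Xi)$ with $\Xi\in\Lambda^+T\wedge\Lambda^-N$. Suppose that the assertion fails. A limit of separating functionals gives a non-zero linear form $\eta$ on $(\Lambda^4_7)^\perp$, non-negative on $\mathcal P$, with
$$\eta(\mathrm{vol}_N)=0,\qquad\eta(\tfrac12\Phi_2+\Xi)\le0 .$$

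The quadratic form $-\eta(\omega\wedge\omega)$ on $\Lambda^2_{21}$ is non-negative and vanishes on $\Lambda^-N$. So $\Lambda^-N$ lies in its kernel, and pairing with $\omega_i+\mu_i$ gives $\eta(\Xi)=0$. Summing its values on the $\omega_i+\mu_i$ gives
$$0\le2\eta(\Phi_2)-6\eta(\mathrm{vol}_T).$$
Since $\eta(\Phi_2)\le0\le\eta(\mathrm{vol}_T)$, both numbers vanish. Then $\eta(\Phi)=0$, which contradicts the strict positivity of $\Phi$. ∎

The forms $\psi_\tau=e^{-\tau\Delta}\delta_Q$ are closed and have no $\Lambda^4_7$–component. Let $d$ denote the distance to $Q$. The short-time expansion of the heat kernel gives
$$\psi_\tau=(4\pi\tau)^{-2}e^{-d^2/4\tau}\,\mathrm{vol}_N+O(\tau^{-3/2}e^{-d^2/c\tau}).\tag{7.1}$$
By the Feynman–Kac formula, $e^{-\tau\nabla^*\nabla}$ preserves the parallel convex cone $\mathcal P$. Since $\Delta-\nabla^*\nabla$ has order zero, Duhamel's formula gives
$$\operatorname{dist}(\psi_\tau,\mathcal P)\le c\tau^{-1}e^{-d^2/c\tau}.\tag{7.2}$$

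For small $r>0$ put $\rho=(d^2+r^2)^{1/2}$. Let $u$ be $\rho^{-1}$, cut off outside a fixed tubular neighbourhood of $Q$. Near $Q$, its Hessian is $H+O(\rho^{-2})$, where $H$ is a symmetric endomorphism of $N$ with
$$|H|\le c\rho^{-3},\qquad-\operatorname{tr}H=\rho^{-3}(4-3d^2/\rho^2)\ge\rho^{-3}.$$
Define
$$\Psi_r=c_1\int_{r^2}^1\tau^{-1/2}\psi_\tau\,d\tau-d(\iota_{\nabla u}\Phi)+c_2\Phi .$$
The middle term involves the operator $dd^\Phi$ of [HL09], and equals $-(\operatorname{Hess}u)\cdot\Phi$. Thus $\Psi_r$ is closed and has no $\Lambda^4_7$–component.

By (7.1), the integral is $f\,\mathrm{vol}_N+O(\rho^{-2})$ near $Q$, with $f$ comparable to $\rho^{-3}$. The endomorphisms $\rho^3H$ range in a compact set on which the trace is negative. Choose $c_1$ large according to Proposition 7.1. Then choose $c_2$ large to deal with the region where $\rho$ is not small.

With these choices, the distance from $\Psi_r$ to the boundary of $\mathcal P$ is at least $\rho^{-3}/c$ everywhere, uniformly in $r$. Also $|\Psi_r|\le c\rho^{-3}$, so $\Psi_r$ is bounded in $L^1$.

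By (7.2), $\operatorname{dist}(\psi_{r^2},\mathcal P)\le cr\rho^{-3}$. Hence $\psi_{r^2}+\sqrt r\,\Psi_r$ is closed and strictly positive for small $r$. It converges to $\delta_Q$ as $r\to0$. ∎
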